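\documentclass[10pt, a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[round]{natbib}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\opt}{OPT}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\rent}{rent}
\DeclareMathOperator{\diam}{diam}

\title{One Routing for All Price Lists:\\ An Optimal Function-Oblivious Algorithm for Online Buy-at-Bulk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the online buy-at-bulk problem, requests are routed through a network as they arrive, and every edge faces a multi-option ski rental problem for its load. A routing algorithm is \emph{function-oblivious} if it never looks at the options. Gupta, Ravi, Talwar, and Umboh gave a deterministic function-oblivious $O(\log^{2.5}k)$-competitive algorithm for $k$ unit demands with a common sink, and asked whether $O(\log k)$ is possible. We show that it is, even for arbitrary source--sink pairs. Our deterministic algorithm outputs one routing that is $O(\log k)$-competitive for all nondecreasing subadditive cost functions at once, and it needs no advance knowledge of the metric. This ratio is optimal. For integer demands of total size $W$, the ratio is $O(\log W)$. We also show that the dependence on the demands cannot be removed: on $k$ requests with arbitrary demands, every randomized function-oblivious algorithm has ratio $\Omega((\log k/\log\log k)^2)$, even with a common sink and a known graph.
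\end{abstract}

\section{Introduction}
The \emph{multi-option ski rental problem} asks us to cover a growing demand from a price list whose $i$-th option covers $u_i$ units at cost $c_i$. The problem is by now well understood. \citet{slla} give a deterministic $4$-competitive and a randomized $e$-competitive algorithm, both best possible, along with algorithms that use a prediction of the demand. For the optimal use of such predictions, see \citet{sla} and \citet{degryse}.

In a network, the demand on an edge depends on how we route. This leads to the \emph{online buy-at-bulk problem} \citep{salman,aa}. Requests between pairs of vertices arrive one by one, and each must be given a path immediately. An option is now a cable of capacity $u_i$ that costs $c_i$ per unit length, and each edge must have enough cables for its load. If $f(x)$ is the cheapest way to cover $x$ units, then an edge of length $|e|$ and load $x_e$ costs $|e|f(x_e)$, up to the constant factor lost by ski rental. The main difficulty is therefore the choice of paths.

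Good paths depend on the price list. If $f$ is linear, we want shortest paths. If $f$ is constant, we want a Steiner forest. An algorithm is \emph{function-oblivious} if it chooses its paths without seeing $f$ and is competitive for every $f$. For $k$ unit demands with a common sink, \citet{grtu} gave a deterministic $O(\log k)$-competitive algorithm when $f$ is known. Their function-oblivious algorithms have ratios $O(\log^2k)$ with randomization and $O(\log^{2.5}k)$ without, and they left open whether $O(\log k)$ can be achieved.

In this paper, we answer this question affirmatively, and without assuming a common sink. We give a deterministic online algorithm whose single routing costs $O(\log k)\cdot\opt_f$ for every nondecreasing subadditive $f$. No online algorithm does better even for constant $f$ \citep{iw}. Thus, for unit demands, ignoring the price list costs only a constant factor in the optimal competitive ratio. For integer demands of total size $W$, our ratio is $O(\log W)$.

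Section~\ref{sec:alg} describes the algorithm. There are logarithmically many relevant distance scales, and logarithmically many \emph{levels} of traffic at which a price list may switch from renting to buying. Building a separate network for each scale and level loses the product of these two numbers. Our algorithm pays for each level separately only in \emph{crowded} places, where many well-separated terminals lie close together. Elsewhere, all levels share a constant number of hubs and edges on average.

Section~\ref{sec:analysis} gives the analysis. Its central step, Lemma~\ref{lem:crowd}, shows that the crowded places of \emph{all scales together} have total size proportional to the optimum. Hence we pay the number of levels on a total of $O(\opt)$, and a constant on a total of $O(\log W)\opt$. The two logarithms add.

In Section~\ref{sec:lb}, we turn to lower bounds. We show that $\log W$ cannot be replaced by the logarithm of the number of requests: with arbitrary demands, every function-oblivious algorithm has ratio $\Omega((\log k/\log\log k)^2)$, even if it is randomized and the requests share a sink. In contrast, the offline single-sink problem has a function-oblivious constant-factor approximation \citep{gp}.

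\paragraph{Related Work}
Function-oblivious routing was introduced by \citet{ge}, whose reduction to rent-or-buy functions we use. If the $n$-vertex graph is known in advance, random tree embeddings give a function-oblivious ratio of $O(\log n)$ in expectation for each fixed $f$ \citep{aa,frt}, and \citet{ghr} give $O(\log^2n)$, which can be derandomized. If the metric is revealed online, tree embeddings have distortion $O(\log k\log\Phi)$, where $\Phi$ is the aspect ratio, and this is nearly tight \citep{bfu}. Deterministic $O(\log k)$-competitive algorithms for Steiner forest and for rent-or-buy are due to \citet{bc} and \citet{umboh}.

We borrow several ideas. Classifying terminals by the demand around them, and running an online greedy spanner \citep{althofer} for each class, follows \citet{grtu}. Lemma~\ref{lem:crowd} is an elementary metric analogue of the multiscale estimates in the analyst's traveling salesman theorem \citep{jones}. Our lower bound uses a recursive high-girth graph of the kind that \citet{bfu} used against online tree embeddings. The new part there is the choice of demands, which makes the argument apply to arbitrary routings.

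\section{Preliminaries} \label{sec:prelim}
We have a connected undirected graph with positive edge lengths $|e|$ and shortest-path metric $d$. Request $r=1,\dots,k$ consists of two distinct \emph{terminals} $s_r,t_r$ and a demand $w_r\in\mathbb{Z}_+$, and must be assigned an $s_r$--$t_r$ path on arrival. Let $W:=\sum_rw_r$. Neither $k$ nor $W$ is known in advance. Logarithms are to base $2$, and we assume $k\ge2$.

A function $f:\mathbb{Z}_{\ge0}\to\mathbb{R}_{\ge0}$ is \emph{admissible} if it is nondecreasing and subadditive and $f(0)=0$. This includes all nondecreasing concave functions with $f(0)=0$, and the optimal cost function of every multi-option ski rental instance. If $x_e$ is the total demand routed through $e$, we let $\cost_f:=\sum_e|e|f(x_e)$. Its minimum over all routings is $\opt_f$. For $f(x)=\min(x,M)$, we write $\cost_M$ and $\opt_M$.

Our algorithm uses only the distances between terminals that have already arrived. It outputs walks made of \emph{virtual edges}, each of which joins two terminals and stands for a fixed shortest path. By subadditivity and monotonicity, we may pay for each virtual edge separately, and we may shortcut each walk to a path.

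The next two lemmas are standard. Their proofs are in Appendix~\ref{app:prelim}.

\begin{lem}\label{lem:basis}
If a routing satisfies $\cost_M\le\alpha\opt_M$ for every power of two $M\le2W$, then $\cost_f\le4\alpha\opt_f$ for every admissible $f$.
\end{lem}

A \emph{spanner} is a graph, initially empty, that serves calls to connect two objects. On a call, it adds the two objects as vertices and sets $s:=\lceil\log n\rceil$, where $n$ is its current number of vertices. If the objects are joined by a path with at most $2s$ edges, it returns that path. Otherwise it adds and returns the direct edge.

\begin{lem}\label{lem:spanner}
A spanner with $n$ vertices has at most $8n$ edges.
\end{lem}

\section{Deterministic Algorithm} \label{sec:alg}
The algorithm uses the constants $L:=256$, $C:=6400L$, and $Q:=2C$, which we have not optimized. \emph{Scale} $j\in\mathbb{Z}$ has length $\rho_j:=2^j$.

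When request $r$ arrives, let $J:=\lfloor\log d(s_r,t_r)\rfloor$. Each of its two terminals makes one \emph{visit} at each scale $J-\lceil\log r\rceil,\dots,J$. A visit $x$ is located at its terminal and has weight $w(x):=w_r$. Section~\ref{sec:hubs} assigns a hub to each visit, and Section~\ref{sec:route} connects these hubs.

\subsection{Levels, Posts, and Hubs}\label{sec:hubs}
The scales are handled independently. In this subsection, all objects belong to one scale $j$, and $\rho:=\rho_j$. Visits are processed one at a time.

\paragraph{Levels}
The level $\lev(x)$ of a new visit $x$ is the least integer $\ell\ge0$ such that $x$ and the earlier level-$\ell$ visits within distance $\rho/4$ of $x$ have total weight at most $2^\ell$. All visits of one scale have total weight at most $2W$, so there are at most $K:=\lceil\log 2W\rceil+1$ levels.

A visit $x$ is \emph{$\ell$-crowded} if there are $C$ visits of level at least $\ell$ that lie within distance $L\rho$ of $x$ and are more than $\rho$ apart from each other. An $\ell$-crowded visit stays $\ell$-crowded, and it is also $\ell'$-crowded for every $\ell'\le\ell$.

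\paragraph{Posts}
For $\ell=0,\dots,\lev(x)$, if no level-$\ell$ \emph{post} lies within distance $\rho$ of $x$, we create one at $x$. We then fix a level-$\ell$ post $p_\ell(x)$ within distance $\rho$ of $x$, and write $p(x):=p_{\lev(x)}(x)$. Posts of equal level are more than $\rho$ apart.

\paragraph{Hubs}
Each post is \emph{served} by a \emph{hub}, chosen when the post is created. A hub has a fixed location and a fixed level, and it may serve posts of any level. For a new post $p$, we do the following.
\begin{enumerate}
\item Let $h$ be a hub of highest level within distance $16\rho$ of $p$, and let $c:=\lev(h)$. If there is no such hub, let $c:=-1$.
\item Let $U(p)$ be the set of hubs $g$ that serve an earlier post $p'$ with $d(p,p')\le2\rho$ and $\lev(p')>\max\{c,\lev(g)\}$.
\item If $c\ge0$ and $|U(p)|<Q$, then $h$ serves $p$. Otherwise $p$ \emph{opens} a new hub, which serves $p$. The new hub takes the location and level of a highest-level post within distance $8\rho$ of $p$, possibly $p$ itself.
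\end{enumerate}
The hub of a visit $x$ is the hub serving $p(x)$. It lies within distance $17\rho$ of $x$. Every post or hub of level $\ell$ is located at a visit of level at least $\ell$.

We call a hub \emph{$\ell$-low} if its level is below $\ell$ but it serves a post of level at least $\ell$. The rule above keeps such hubs rare.

\begin{lem}\label{lem:hubs}
The following hold at all times.
\begin{enumerate}[(a)]
\item Of two hubs within distance $8\rho$ of each other, the later one has strictly higher level.
\item A set of posts of level at least $\ell$ and diameter at most $2\rho$ is served by at most $Q$ hubs of level below $\ell$.
\item If a visit $x$ is not $\ell$-crowded, then the posts of level at least $\ell$ within distance $L\rho$ of $x$ are served by at most $CQ$ hubs of level below $\ell$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) A hub opened by $p$ has level above $c$, since either $c=-1$ or $U(p)\ne\emptyset$. Every earlier hub within $8\rho$ of it lies within $16\rho$ of $p$, and so has level at most $c$.

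(b) Let $p$ be the last post of the set that is served by a hub of level below $\ell$. A hub opened by $p$ would have level at least $\lev(p)\ge\ell$. So $p$ opened no hub, $c<\ell$, and $|U(p)|<Q$. Every hub of level below $\ell$ that serves an earlier post of the set belongs to $U(p)$.

(c) Take a maximal subset of these posts with pairwise distances above $\rho$. It has fewer than $C$ members. Apply (b) to the posts within $\rho$ of each member.
\end{proof}

\subsection{Routing}\label{sec:route}
A \emph{link} is a pair of visits of one request: either two visits of the same terminal at consecutive scales, or the two visits at scale $J$. We join each terminal to the hub of its lowest-scale visit by a direct edge. It remains to connect the two hubs of each link. We do this with two kinds of moves.

\paragraph{Short Moves}
A \emph{short move} connects the hubs serving two posts $p_i(x)$ and $p_{i'}(y)$, where $x=y$ or $\{x,y\}$ is a link. Its level is $\ell:=\min\{i,i'\}$. We make a short move only when neither $x$ nor $y$ is $\ell$-crowded.

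For a hub $a$, a level $\ell'$, and a scale $j$, define the list $\Gamma(a,\ell',j)$ as follows. Go through the scale-$j$ hubs of level at least $\ell'$ within distance $51\rho_j$ of $a$, in order of creation. Keep each one that is more than $\rho_j$ away from all those kept before it. This list only grows over time.

Let $a$ and $b$ be the two hubs to be connected, with $\lev(a)\le\lev(b)$, and let $j$ be the scale of $b$. Then $d(a,b)\le51\rho_j$.
\begin{itemize}
\item If $\lev(b)<\ell$, we use the direct edge $ab$.
\item Otherwise we step from $a$ to a member $a_1$ of $\Gamma(a,\max\{\ell,\lev(a)\},j)$ that lies within $\rho_j$ of $b$ and was created no later than $b$. While $a_s\ne b$, we step from $a_s$ to a member $a_{s+1}$ of $\Gamma(a_s,\lev(a_s)+1,j)$ with the same two properties.
\end{itemize}
If $a_s\ne b$, then $\lev(a_s)<\lev(b)$ by Lemma~\ref{lem:hubs}(a). So $b$ is a candidate for every list we consult, and the required member exists. The levels of $a_1,a_2,\dots$ increase strictly, so we reach $b$.

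Every list we consult has \emph{fewer than $C$ members at that moment}. Indeed, its members have level at least $\ell$, are more than $\rho_j$ apart, and lie within $119\rho_j$ of a scale-$j$ visit that is not $\ell$-crowded.

\paragraph{Spanner Moves}
For each level $\ell$ and scale $j$, we keep a spanner $S_{\ell,j}$ whose vertices are posts. An edge between two posts stands for the virtual edge between their hubs. All edges of $S_{\ell,j}$ will have length at most $51\rho_j$. Each spanner has $O(kK)$ vertices, so each call returns a path with $O(K)$ edges.

\paragraph{Serving a Link}
Consider a link $\{x,y\}$ of weight $w$ with $\lev(x)\le\lev(y)$. Its \emph{level} is $i:=\lev(x)$, and its \emph{scale} $j$ is the scale of $y$. If neither $x$ nor $y$ is $i$-crowded, we make a short move between $p(x)$ and $p(y)$. Otherwise the link is \emph{crowded}, and we descend from $p(y)$ as follows. Each post $q$ has a counter $z(q,i)$ for each level $i$, initially $0$.
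\begin{enumerate}
\item Let $\ell_1$ be the least $\ell\in[i,\lev(y)]$ such that $y$ is not $\ell$-crowded, and make a short move from $p(y)$ to $p_{\ell_1}(y)$. If there is no such $\ell$, let $\ell_1:=\lev(y)$ and make no move.
\item For $\ell=\ell_1,\ell_1-1,\dots,i+1$, we are at the post $q=p_\ell(y)$. If $z(q,i)+w>2^{(\ell+i)/2}$, we declare $q$ an \emph{$i$-exit} and go to Step~3. Otherwise we add $w$ to $z(q,i)$ and move to $p_{\ell-1}(y)$ through $S_{\ell-1,j}$.
\item We move from the current post to $p(x)$ through $S_{i,j}$.
\end{enumerate}
Whenever Step~2 uses $S_{\ell-1,j}$, the visit $y$ is $(\ell-1)$-crowded. This completes the description of the algorithm. It never refers to $f$, and it runs in polynomial time, since crowdedness can be tested by enumerating sets of $C$ visits.

\begin{thm}\label{thm:main}
The algorithm is deterministic, and on every input its routing satisfies
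\[
\cost_f\le O(\log W)\cdot\opt_f\qquad\text{for all admissible }f.
\]
In particular, it is $O(\log k)$-competitive for all admissible $f$ simultaneously when the demands are unit.
\end{thm}

Given a list of cables, we can let each edge buy its cables with the deterministic $4$-competitive multi-option ski rental algorithm \citep[Theorem~1]{slla}, treating each unit of load as one day. This gives the following.

\begin{cor}
For every list of cables, the cables bought online along this one routing cost $O(\log W)$ times the offline optimum for that list.
\end{cor}

\section{Analysis} \label{sec:analysis}
By Lemma~\ref{lem:basis}, it suffices to fix $M=2^m\le2W$ and to prove $\cost_M=O(K)\opt_M$.

We use three quantities, all evaluated at the end of the input. Let $n_{\ell,j}$ be the number of posts of level $\ell$ and scale $j$. Let $v_{\ell,j}$ be the total weight of the visits of level $\ell$ and scale $j$. A visit or post is \emph{$(\ell,j)$-marked} if its scale is $j-1$, $j$, or $j+1$ and it lies within distance $4\rho_j$ of an $\ell$-crowded visit of scale $j$. Define
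\begin{align*}
X_{\ell,j}:={}&\#\{(\ell,j)\text{-marked posts of level $\ell$ or $\ell+1$}\}\\
&+2^{-\ell}\cdot(\text{total weight of the $(\ell,j)$-marked visits of level $\ell$}).
\end{align*}
Finally, let
\[
N_\ell:=\sum_j\rho_jn_{\ell,j},\qquad V_\ell:=\sum_j\rho_jv_{\ell,j},\qquad X_\ell:=\sum_j\rho_jX_{\ell,j}.
\]
These vanish for $\ell\ge K$. We first bound the algorithm's cost by these quantities, and then bound the quantities by the optimum.

\subsection{Cost of the Algorithm}
Let $A_{m,j}$ be the set of scale-$j$ hubs that have level at least $m$ or are $m$-low. An edge used by short moves is \emph{heavy} if
\begin{enumerate}[(i)]
\item some short move uses it to step from a hub $a$ with $\lev(a)\ge m$ to a member of $\Gamma(a,\lev(a),\cdot)$ or $\Gamma(a,\lev(a)+1,\cdot)$, or
\item some short move of level at least $m$ uses it.
\end{enumerate}
The next two lemmas say that the levels share hubs and edges outside the crowded places. Their proofs are deferred to Appendix~\ref{app:count}.

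\begin{lem}\label{lem:hubcount}
For every scale $j$, we have $|A_{m,j}|=O(n_{m,j}+KX_{m,j})$.
\end{lem}

\begin{lem}\label{lem:edgecount}
The heavy edges have total length $O(N_m+KX_m)$.
\end{lem}

\begin{lem}\label{lem:cost}
We have
\[
\cost_M=O\Bigl(K\opt_M+MN_m+\sum_{\ell<m}(m-\ell+1)V_\ell+K\sum_{\ell\le m}2^\ell X_\ell+M\sum_{\ell>m}X_\ell\Bigr).
\]
\end{lem}
\begin{proof}
For each virtual edge, we may pay either $M$ or its load, times its length.

\emph{Edges at the terminals.} The two such edges of request $r$ have length at most $17d(s_r,t_r)/r$ each. Since $\min(w_r,M)\,d(s_r,t_r)\le\opt_M$, these edges cost $O(\log k)\opt_M$ in total.

\emph{Short moves.} We pay $M$ on the heavy edges, which gives $O(MN_m+KMX_m)$ by Lemma~\ref{lem:edgecount}. On the other edges we pay the load. A short move of level $\ell<m$ uses at most $m-\ell+1$ edges that are not heavy: its first edge, and the steps leaving those $a_s$ whose level lies in $[\ell,m)$. A link of level $i$ makes at most one short move, and that move has level at least $i$. Each visit belongs to at most two links. So these edges cost $O(\sum_{i<m}(m-i+1)V_i)$.

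\emph{Spanner moves.} Fix $S_{\ell,j}$ and let $X^*:=X_{\ell,j-1}+X_{\ell,j}+X_{\ell,j+1}$. The crowded links of level $\ell$ and scale $j$ have total weight at most $2\cdot2^\ell X^*$, because each contains a marked visit of level $\ell$.

A post of level $\ell'>\ell$ becomes an $\ell$-exit only when the links of this kind that have reached it weigh more than $2^{(\ell'+\ell)/2}$ in total. Each link reaches at most one post per level. Hence the number of $\ell$-exits of scale $j$ is at most
\[
\sum_{\ell'>\ell}\frac{2\cdot2^\ell X^*}{2^{(\ell'+\ell)/2}}\le5X^*.
\]
Every other vertex of $S_{\ell,j}$ is a marked post of level $\ell$ or $\ell+1$, and is counted in $X^*$. By Lemma~\ref{lem:spanner}, the spanner has $O(X^*)$ edges. If $\ell\ge m$, we pay $M$ on each of them, for a cost of $O(M\rho_jX^*)$.

If $\ell<m$, we pay the load. The calls to $S_{\ell,j}$ from Step~3 have total weight at most $2\cdot2^\ell X^*$. Each call from Step~2 leaves a marked post of level $\ell+1$. By the counters, the total weight leaving one such post is at most $\sum_{i\le\ell}2^{(\ell+1+i)/2}\le5\cdot2^\ell$. Each call uses $O(K)$ edges, so the cost is $O(K2^\ell\rho_jX^*)$. Summing over $\ell$ and $j$ proves the lemma.
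\end{proof}

\subsection{Charging to the Optimum}
Fix an optimal routing for $\min(x,M)$. We regard each edge of the graph as a line segment and extend $d$ to its interior points. Let $F$ be the union of the edges with optimal load at least $M$, and let $|F|$ be its length. Let $R$ be the sum of length times optimal load over all other edges. Then $\opt_M=M|F|+R$.

For a visit $a$ of scale $j$, let $I_a$ be the set of points on the optimal path of its request whose distance from $a$ lies in $(\rho_j/32,\rho_j/16]$. Every distance in this range occurs, so $I_a$ has length at least $\rho_j/32$. Let $\rent(a)$ be the length of $I_a\setminus F$. The sets $I_a$ of a single request are disjoint, so
\begin{equation}\label{eq:rent}
\sum_aw(a)\rent(a)\le R.
\end{equation}

We need two consequences of the definition of levels. The first is
\begin{equation}\label{eq:light}
\text{the level-$\ell$ visits of scale $j$ in a set of diameter at most $\rho_j/4$ weigh at most $2^\ell$,}
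\end{equation}
which follows by considering the last of these visits.

The second is that every visit $x$ of scale $j$ and level at least $\ell$ has an \emph{$\ell$-support}. This is a probability distribution on scale-$j$ visits within $\rho_j/4$ of $x$, defined as follows. If $w(x)\ge2^{\ell-2}$, it is the point mass at $x$. Otherwise $\ell\ge1$, and since $x$ did not receive level $\ell-1$, the level-$(\ell-1)$ visits within $\rho_j/4$ of $x$ weigh more than $2^{\ell-2}$. We then distribute the mass over them in proportion to weight. The $\ell$-support of a post is that of the visit that created it.

An $\ell$-support gives a visit $a$ mass at most
\[
\beta_\ell(a):=\mathbf{1}\bigl[w(a)\ge2^{\ell-2}\bigr]+\frac{4w(a)}{2^\ell}\,\mathbf{1}\bigl[\lev(a)\in\{\ell-1,\ell\}\bigr].
\]
Let $R_\ell:=\sum_a2^\ell\beta_\ell(a)\rent(a)$. Since $\sum_\ell2^\ell\beta_\ell(a)\le16w(a)$, Equation~\eqref{eq:rent} gives
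\begin{equation}\label{eq:Rl}
\sum_\ell R_\ell\le16R.
\end{equation}
If two visits of scale $j$ are more than $\rho_j$ apart, then their supports are more than $\rho_j/2$ apart.

\begin{lem}\label{lem:scales}
We have $MN_m+\sum_{\ell<m}(m-\ell+1)V_\ell=O(K)\opt_M$.
\end{lem}
\begin{proof}
Fix a scale $j$. The scale-$j$ visits $a$ whose sets $I_a$ contain a given point form a set of diameter at most $\rho_j/8$. So those of level $\ell$ weigh at most $2^\ell$ by~\eqref{eq:light}, and together they meet the $m$-support of at most one level-$m$ post. Integrating over $F$ gives
\[
\frac{\rho_j}{32}v_{\ell,j}\le2^\ell|F|+\sum_{a:\lev(a)=\ell}w(a)\rent(a),\qquad
\frac{\rho_j}{32}n_{m,j}\le|F|+\sum_a\beta_m(a)\rent(a),
\]
where both sums range over visits of scale $j$. We have $\sum_{\ell<m}(m-\ell+1)2^\ell=O(M)$ and $m\le K$. Hence scale $j$ contributes $O(M|F|+K\sum_aw(a)\rent(a))$.

Let $D:=\max_rd(s_r,t_r)\le\opt_M$. No visit has $\rho_j>D$. The $O(K)$ scales with $D/W\le\rho_j\le D$ contribute $O(K)\opt_M$ by~\eqref{eq:rent}. At every scale, $\sum_\ell v_{\ell,j}\le2W$. Also $Mn_{m,j}\le8W$, because the $m$-supports of the level-$m$ posts lie on disjoint sets of visits, each of weight at least $M/4$. So the scales with $\rho_j<D/W$ contribute $O(KW)\cdot D/W=O(K)\opt_M$.
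\end{proof}

The next lemma also sums over all scales, but it loses no logarithm.

\begin{lem}\label{lem:crowd}
For every level $\ell$, we have $X_\ell=O(|F|+2^{-\ell}R_\ell)$.
\end{lem}
\begin{proof}
For $\delta>0$, let $H(\delta)$ be the infimum of $\sum_{B\in\mathcal{B}}\diam B$ over all finite covers $\mathcal{B}$ of $F$ by sets of diameter at most $\delta$. The function $H$ is nonincreasing, and $0\le H\le|F|$. We will show that crowded places force $H$ to drop.

Fix a scale $j$ and write $\rho:=\rho_j$. Choose a maximal set of $\ell$-crowded scale-$j$ visits that are more than $4L\rho$ apart, and call them \emph{centers}. Let $t$ be their number. For each center, choose $C$ \emph{witnesses} of its crowdedness. All $Ct$ witnesses are more than $\rho$ apart.

Define a measure $\omega_j$ on visits by adding up
\begin{itemize}
\item the $\ell$-supports of the witnesses,
\item the $\ell$-supports of the $(\ell,j)$-marked posts of level $\ell$ or $\ell+1$, and
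\item mass $w(a)/2^\ell$ on each $(\ell,j)$-marked visit $a$ of level $\ell$.
\end{itemize}
The total mass is $Ct+X_{\ell,j}$, and $\omega_j(a)\le4\beta_\ell(a)$ for every visit $a$.

Let $\mathcal{B}$ be a finite cover of $F$ by sets of diameter at most $\rho/100$. Let $\mathcal{B}'$ consist of the sets of $\mathcal{B}$ that meet $I_a$ for some $a$ with $\omega_j(a)>0$. We make three observations.

First, for every $a$ with $\omega_j(a)>0$, the sets of $\mathcal{B}$ that meet $I_a$ have total diameter at least $\rho/64-\rent(a)$. Indeed, the map $d(a,\cdot)$ is $1$-Lipschitz and sends $I_a$ onto an interval of length at least $\rho/64$. The image of $I_a\setminus F$ has measure at most $\rent(a)$, and the images of these sets cover the rest.

Second, for every $B\in\mathcal{B}$, the visits $a$ with $I_a\cap B\ne\emptyset$ have total mass at most $10$. Indeed, for each $j'\in\{j-1,j,j+1\}$, those of scale $j'$ form a set of diameter at most $\rho_{j'}/8+\rho/100\le\rho_{j'}/4$. This set meets the support of at most one post of level $\ell$ and of at most one post of level $\ell+1$. By~\eqref{eq:light}, it gets mass at most $1$ from the third item above. This accounts for mass $9$ over the three scales, and the witnesses add at most $1$.

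Third, every set in $\mathcal{B}'$ lies within distance $(4L+5)\rho\le5L\rho$ of a center.

By the first two observations,
\[
10\sum_{B\in\mathcal{B}'}\diam B\ \ge\ (Ct+X_{\ell,j})\frac{\rho}{64}-\sum_a\omega_j(a)\rent(a).
\]
By the third, we can replace $\mathcal{B}'$ by the $t$ balls of radius $5L\rho$ around the centers and still cover $F$. These balls have total diameter at most $10L\rho t=Ct\rho/640$, so the witnesses pay for them. Taking the infimum over $\mathcal{B}$ gives
\[
\frac{\rho_jX_{\ell,j}}{640}\ \le\ H(\rho_j/100)-H(10L\rho_j)+\frac1{10}\sum_a\omega_j(a)\rent(a).
\]
Now sum over $j$. Since $1000L<2^{18}$, the differences of $H$ telescope to at most $18|F|$. A visit has positive mass in at most three of the measures $\omega_j$, so the last terms sum to $O(2^{-\ell}R_\ell)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:crowd} and Equation~\eqref{eq:Rl},
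\[
K\sum_{\ell\le m}2^\ell X_\ell=O\bigl(K(M|F|+R)\bigr)
\qquad\text{and}\qquad
M\sum_{m<\ell<K}X_\ell=O(KM|F|+R).
\]
Together with Lemmas~\ref{lem:cost} and~\ref{lem:scales}, this shows $\cost_M=O(K)\opt_M$. Since $K=O(\log W)$, the theorem follows from Lemma~\ref{lem:basis}.
\end{proof}

\section{Lower Bounds} \label{sec:lb}
With unit demands, a common sink, and $f(x)=\min(x,1)$, the problem is online Steiner tree. Its competitive ratio is $\Omega(\log k)$ \citep{iw}, so Theorem~\ref{thm:main} is optimal for unit demands. With large demands, the problem becomes strictly harder.

\begin{thm}\label{thm:lb}
Suppose that a randomized function-oblivious algorithm satisfies $\E[\cost_M]\le\alpha\opt_M$ for every $M$ and every input with at most $k$ requests of arbitrary demands. Then $\alpha=\Omega((\log k/\log\log k)^2)$. This holds even if the graph is known in advance and all requests have the same sink.
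\end{thm}

The hard instances have aspect ratio at most $k$, where online tree embeddings give $O(\log^2k)$ \citep{bfu}. So the bound is nearly tight on them.

The idea is to offer many candidate paths at each scale, with increasing demands. One value of $M$ forces the algorithm to avoid most edges of a typical candidate, and high girth makes the detours long. Another value of $M$ then counts only the last candidate of every scale, so the detours of all scales add up. The full proof is in Appendix~\ref{app:lb}.

\appendix
\section{Deferred Proofs in Section~\ref{sec:prelim}}\label{app:prelim}
\begin{proof}[Proof of Lemma~\ref{lem:basis}]
Rounding $M$ up to a power of two shows that $\cost_M\le2\alpha\opt_M$ for all $M\in\{1,\dots,W\}$. Let $\bar f(0):=0$, and let $\bar f(x):=\min_{u\in\{1,\dots,W\}}f(u)(1+x/u)$ for $x\ge1$. Since $f(x)\le\lceil x/u\rceil f(u)$, we have $f\le\bar f\le2f$ on $\{0,\dots,W\}$. The function $\bar f$ is nondecreasing and concave. So on this range it equals $\sum_{M=1}^Wa_M\min(x,M)$ for some $a_M\ge0$. Therefore
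\[
\cost_f\le\sum_Ma_M\cost_M\le2\alpha\sum_Ma_M\opt_M\le2\alpha\opt_{\bar f}\le4\alpha\opt_f.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spanner}]
The edges added while $s$ has a given value form a graph with at most $2^s$ vertices and girth at least $2s+2$. If there were more than $2\cdot2^s$ of them, this graph would have a subgraph of minimum degree at least $3$. A ball of radius $s$ in that subgraph would contain more than $2^s$ vertices, a contradiction. Summing over $s\le\lceil\log n\rceil$ gives at most $8n$ edges.
\end{proof}

\section{Deferred Proofs in Section~\ref{sec:analysis}}\label{app:count}
\begin{proof}[Proof of Lemma~\ref{lem:hubcount}]
All objects have scale $j$. Write $\rho:=\rho_j$ and $n:=n_{m,j}$. Every post or hub of level at least $m$ lies within $\rho$ of a level-$m$ post. By Lemma~\ref{lem:hubs}(b), there are therefore at most $Qn$ hubs that are $m$-low. It remains to bound the number $T$ of hubs of level at least $m$. We distinguish them by the value of $c$ when they were opened.

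\subparagraph{Case 1. $c<m$.}
No earlier hub of level at least $m$ lies within $8\rho$ of the new hub. So the hubs of this kind are more than $8\rho$ apart, and there are at most $n$ of them.

\subparagraph{Case 2. $c\ge m$.}
The opening post $p$ has $|U(p)|\ge Q$. In particular, it lies within $2\rho$ of a post of level above $m$, and so within $3\rho$ of a level-$m$ post $z$. Assign the opening to $z$.

Consider two openings assigned to $z$, first by $p_1$ and later by $p_2$. Let $h_1$ be the hub opened by $p_1$, so that $\lev(h_1)>m$. We claim that
\begin{equation}\label{eq:disj}
\lev(g_1)<\lev(h_1)\le\lev(g_2)\qquad\text{for all }g_1\in U(p_1),\ g_2\in U(p_2).
\end{equation}
The first inequality holds because $g_1$ serves a post of higher level than its own within $2\rho$ of $p_1$, and $h_1$ has at least the level of that post.

For the second, note that $d(h_1,p_2)\le14\rho$. So the value $c$ of $p_2$ is at least $\lev(h_1)$, and $g_2$ serves a post $p'$ with $d(p',p_2)\le2\rho$ and $\lev(p')>\lev(h_1)$. Since $d(p',p_1)\le8\rho$, the choice of $h_1$ implies that $p'$ was created after $h_1$. Since $d(p',h_1)\le16\rho$, the hub serving $p'$ has level at least $\lev(h_1)$. This proves~\eqref{eq:disj}.

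Let $\tau(z)$ be the number of openings assigned to $z$. The hubs they open have strictly increasing levels, so $\tau(z)\le K$. By~\eqref{eq:disj}, their sets $U(\cdot)$ are disjoint, and all but the first consist of hubs of level at least $m$. These hubs lie within $21\rho$ of $z$. Hence
\[
\tau(z)\le1+\frac1Q\,\#\{\text{hubs of level at least $m$ within $21\rho$ of $z$}\}.
\]
We use the bound $K$ for the at most $X_{m,j}$ posts $z$ that are $(m,j)$-marked, and the second bound for the others. An unmarked $z$ is located at a visit that is not $m$-crowded. As $42\le L$, each hub lies within $21\rho$ of fewer than $C$ unmarked level-$m$ posts.

Combining both cases gives $T\le2n+KX_{m,j}+(C/Q)T$. Since $Q=2C$, we get $T\le4n+2KX_{m,j}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:edgecount}]
We charge each heavy edge to a hub in some $A_{m,j}$ or to an $(m,j)$-marked level-$m$ post of scale $j$. The edge will have length $O(\rho_j)$. Each hub will receive $O(1)$ edges and each post $O(K)$ edges, so the lemma will follow from Lemma~\ref{lem:hubcount}.

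Recall that a list has fewer than $C$ members when it is last consulted. So each list gives rise to fewer than $C$ edges.

We charge an edge of type (i) to the hub that it leaves. This hub has at most six relevant lists: two levels and three scales. Every other heavy edge is the first edge of a short move of some level $\ell\ge m$ with $\lev(a)<\ell$. In particular, $a$ is $\ell$-low. The edge is either the direct edge $ab$, in which case $b$ is also $\ell$-low, or it leads to a member of $\Gamma(a,\ell,\cdot)$. We call the latter a \emph{list edge}.

\subparagraph{Case 1. A visit $x$ of the move is $m$-crowded at the end of the input.}
We charge the edge to $z:=p_m(x)$. Fix $z$, the level $\ell$, and the scales of $a$ and $b$, and consider the last move with these parameters. Its visits are not $\ell$-crowded at that moment. All posts of all moves with these parameters lie within distance $13\rho$ of both of these visits, where $\rho$ is the length of the post's own scale.

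By Lemma~\ref{lem:hubs}(c), there are at most $CQ$ choices for $a$. For each of them, there are at most $CQ$ direct edges and fewer than $C$ list edges. Summing over $\ell$, the post $z$ receives $O(K)$ edges.

\subparagraph{Case 2. No visit of the move is $m$-crowded at the end of the input.}
We first prove a claim. Fix a hub $g$ of scale $j$ and a level $\ell^*\ge m$. Consider the moves of this case with
\[
\lev(a)<\ell^*\le\ell\qquad\text{and}\qquad d(a,g)\le51\rho_j,
\]
where the scale $j'$ of $a$ differs from $j$ by at most one. We claim that only $O(1)$ distinct hubs $a$ occur in them.

To see this, fix $j'$ and one such move, and let $x$ be the visit on the side of $a$. This visit is not $\ell^*$-crowded at the end, and $d(x,g)\le(17+102)\rho_{j'}$. Every hub $a$ in question serves a post of level at least $\ell^*$ within $(16+102)\rho_{j'}$ of $g$. That post lies within $237\rho_{j'}\le L\rho_{j'}$ of $x$. The claim now follows from Lemma~\ref{lem:hubs}(c).

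We charge a direct edge $ab$ to the hub $b$, which has level at least $m$ or is $m$-low. The claim with $g=b$ and $\ell^*=\max\{m,\lev(b)+1\}$ shows that $b$ receives $O(1)$ such edges.

For a list edge from $\Gamma(a,\ell,j)$, let $\ell_0:=\max\{m,\lev(a)+1\}\le\ell$. Consider, at the end of the input, the scale-$j$ hubs within $51\rho_j$ of $a$ whose levels lie in $[\ell_0,\ell)$.
\begin{itemize}
\item If there are none, then $\Gamma(a,\ell,j)=\Gamma(a,\ell_0,j)$ at all times. We charge the edge to $a$, which has level at least $m$ or is $m$-low. Each hub is charged for at most three lists in this way.
\item Otherwise, let $g$ be one of highest level. Then $\Gamma(a,\ell,j)=\Gamma(a,\lev(g)+1,j)$ at all times, and we charge the edge to $g\in A_{m,j}$. Given $g$, the list is determined by $a$. The claim with $\ell^*=\lev(g)+1$ shows that $g$ is charged for $O(1)$ lists.\qedhere
\end{itemize}
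\end{proof}

\section{Deferred Proof in Section~\ref{sec:lb}}\label{app:lb}
\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Let $\gamma\ge2$ be an integer, and let $\Delta:=2\gamma^2$ and $q:=4\gamma+2$. We construct inputs with at most $k=\gamma^{O(\gamma)}$ requests and show that $\alpha\ge\gamma^2/8$. This proves the theorem. Suppose towards contradiction that $\alpha<\gamma^2/8=\Delta/16$.

\paragraph{Gadget}
There is a $2\Delta$-regular graph with girth above $4\gamma$ and $N=\Delta^{O(\gamma)}$ vertices \citep{es}. Orient it along Euler tours. By Hall's theorem, its arcs then split into $\Delta$ permutations of the vertices.

Take $4\gamma+1$ copies of the vertex set as \emph{layers} $0,\dots,4\gamma$. For every arc $(u,v)$, join $u$ in each layer to $v$ in the next. This layered graph also has girth above $4\gamma$, since each of its cycles projects to a closed non-backtracking walk of the same length. Add two \emph{poles}, one adjacent to all of layer $0$ and one adjacent to all of layer $4\gamma$.

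Following one permutation from one vertex of layer $0$ gives a pole-to-pole path with $q$ edges, which we call a \emph{candidate}. There are $\kappa:=N\Delta$ candidates, and no two share an edge of the layered graph.

\paragraph{Graph}
Let $G_0$ be a single edge of length $1$, one of whose ends is the sink. Obtain $G_h$ by replacing every edge of $G_{h-1}$ with a gadget whose edges have length $q^{-h}$. The input graph is $G_\gamma$.

Each edge of $G_h$ corresponds to a \emph{block} of $G_\gamma$. A block meets the rest of the graph only at its two poles, and every path between them inside the block has length at least $q^{-h}$. So a simple path between two vertices of $G_h$ projects to a simple path in $G_h$, and it crosses the block of every edge of this projection.

\paragraph{Requests}
Choose $c_1,\dots,c_\gamma\in\{1,\dots,\kappa\}$ independently and uniformly. Let $P_0:=G_0$. Let $P_h^c$ be the path in $G_h$ obtained by replacing every edge of $P_{h-1}$ with candidate $c$, and let $P_h:=P_h^{c_h}$. All these paths have length $1$.

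\emph{Stage} $h=1,\dots,\gamma$ consists of the rounds $(h,1),\dots,(h,c_h)$. In round $(h,c)$, every vertex of $P_h^c$ other than the sink requests a connection to the sink. There are at most $k:=\gamma\kappa q^\gamma=\gamma^{O(\gamma)}$ requests in total. The requests of round $(h,c)$ have demand $k^{z(h,c)}$, where
\[
z(h,c):=\sum_{g<h}(c_g-1)(\kappa+1)^{\gamma-g}+c\,(\kappa+1)^{\gamma-h}.
\]
The exponents increase within a stage. All exponents of the stages after $h$ lie strictly between $z(h,c_h-1)$ and $z(h,c_h)$.

Let $E_{h,c}$ be the set of edges of $G_h$ on the projections of the algorithm's paths in round $(h,c)$. Let $B_{h,c}$ consist of the edges of $E_{h,c}$ that are layered edges of $P_h^c$. We write $|\cdot|$ for the total length of a set of edges.

\paragraph{Most Edges of a Typical Candidate Are Avoided}
Fix $c_1,\dots,c_{h-1}$. Consider the input that runs all $\kappa$ rounds of stage $h$ and then stops, and let $M:=k^{z(h,1)}$.

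The requests of earlier stages outside their last rounds have demand at most $M/k$ each, so shortest paths serve them all at cost at most $M$. All other terminals lie in the gadgets that replace the edges of $P_{h-1}$. These gadgets have a spanning tree of length at most $N$. Hence $\opt_M\le2NM$.

Every request of stage $h$ has demand at least $M$, so $\cost_M\ge M\,|\bigcup_cE_{h,c}|$. The sets $B_{h,c}$ are disjoint, and therefore $\sum_c\E|B_{h,c}|\le2\alpha N$. The distribution of $B_{h,c}$ depends neither on $M$ nor on later rounds. In the random input, we thus have
\begin{equation}\label{eq:avoid}
\E|B_{h,c_h}|\le\frac{2\alpha N}{\kappa}=\frac{2\alpha}{\Delta}\le\frac18.
\end{equation}

\paragraph{Avoided Edges Cause Long Detours}
Consider one gadget on $P_{h-1}$, and let $v_0,\dots,v_{4\gamma}$ be the layered vertices of candidate $c_h$ in it. For $\gamma\le i\le3\gamma$, call $v_i$ \emph{good} if neither of its two candidate edges is in $E_{h,c_h}$. For a good $v_i$, let $D_i$ be the first $\gamma$ edges of the projection of its path in round $(h,c_h)$. This \emph{detour} stays in the layered graph, because $v_i$ is more than $\gamma$ edges away from the poles.

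The detour $D_i$ contains no other vertex of the candidate. Otherwise, its part up to the first such vertex would form, together with the candidate, a cycle of length at most $2\gamma$. In particular, $D_i$ contains no candidate edge.

Two detours $D_i$ and $D_{i'}$ are disjoint. Otherwise they would give a $v_i$--$v_{i'}$ path of length at most $2\gamma$ without candidate edges. Together with the candidate, this would yield a cycle of length at most $4\gamma$.

There are $q^{h-1}$ gadgets on $P_{h-1}$, each with $2\gamma+1=q/2$ vertices that may be good. Each edge of $B_{h,c_h}$ spoils at most two of them. So the detours of stage $h$ have total length at least $\gamma\bigl(\tfrac12-2|B_{h,c_h}|\bigr)$. By~\eqref{eq:avoid}, this is at least $\gamma/4$ in expectation.

\paragraph{The Detours Add Up}
Now consider the whole input, with $M:=k^{z(\gamma,c_\gamma)}$. The requests in the last round of each stage have demand at least $M$, and their terminals lie on $P_\gamma$. All other requests have demand at most $M/k$. Hence $\opt_M\le2M$.

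The detours of stage $h$ use no edge of $P_h$, whereas the detours of later stages lie inside the blocks of edges of $P_h$. So the blocks of all detour edges are edge-disjoint. Each of these blocks is crossed by a request of demand at least $M$. It follows that
\[
2\alpha\ \ge\ \E\left[\frac{\cost_M}{M}\right]\ \ge\ \gamma\cdot\frac\gamma4,
\]
which contradicts $\alpha<\gamma^2/8$.
\end{proof}

\end{document}
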